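\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{mtheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal{T}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\pd}{\partial}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Weil--Petersson geodesics detect short curves]{Weil--Petersson geodesics detect short curves and are Teichm\"uller quasi-geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the minimal length of a curve along an arbitrary Weil--Petersson geodesic, from above and below, in terms of its endpoints. The upper bound proves, with a linear rate, the half of the Short Curve Conjecture of Brock, Masur and Minsky that survives the counterexamples of Minsky and Modami: curves that are short in the associated hyperbolic $3$-manifold become short along the geodesic. We also show that every Weil--Petersson geodesic is a uniform quasi-geodesic in the Teichm\"uller metric, and that extremal lengths and Teichm\"uller balls are uniformly quasi-convex with respect to these geodesics.
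\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Brock \cite{Bro}, sending a hyperbolic surface to a short pants decomposition is a quasi-isometry from the Teichm\"uller space $\T(\Sigma)$, with its Weil--Petersson (WP) metric, to the pants graph $\Pa(\Sigma)$. The WP completion contains a totally geodesic stratum for each multicurve, on which that multicurve has length zero \cite{Mas,Wol03}. Aramayona, Parlier and Shackleton \cite{APS} asked whether the corresponding subgraphs of $\Pa(\Sigma)$ are totally geodesic too, and Taylor and Zupan \cite{TZ} proved this for products of Farey graphs. Those papers use the WP metric to predict the behavior of geodesics in the combinatorial model. We study the prediction in the other direction. Given the combinatorics of its endpoints, which strata does a WP geodesic approach, and how closely? A quasi-isometry cannot answer this question, because every point lies at bounded distance from a stratum.

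For Teichm\"uller geodesics \cite{Raf05} and for hyperbolic $3$-manifolds, short curves are governed by the subsurface coefficients $d_Y$ of Masur and Minsky \cite{MM}. For a curve $\alpha$, let $\Y(\alpha)$ be the set of essential subsurfaces, other than annuli and pairs of pants, that have $\alpha$ as a boundary component. Let $d_\alpha$ be the relative twisting about $\alpha$, and put
\[ \omega_\alpha=1+d_\alpha+\sum_{Y\in\Y(\alpha)}[d_Y]_K . \]
Here $[x]_K$ is $x$ if $x\ge K$ and $0$ otherwise. The threshold $K$ is a large constant, and changing it changes $\omega_\alpha$ by a bounded factor. The following is a consequence of the Length Bound Theorem of Brock, Canary and Minsky and of Minsky's estimate for meridian coefficients.

\begin{theorem}[{\cite{BCM}, \cite[\S9]{Min10}}]\label{bcm}
There are $\bar\eps,C>0$, depending only on $\Sigma$, with the following property. Let $M$ be a doubly degenerate hyperbolic structure on $\Sigma\times\mathbb R$ with ending laminations $\lambda^\pm$. Suppose the complex length $z_M(\alpha)$ has real part $\ell_M(\alpha)<\bar\eps$. Then
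\[ C^{-1}\le |z_M(\alpha)|\,\omega_\alpha(\lambda^-,\lambda^+)\le C \quad\text{and}\quad |z_M(\alpha)|^2\le C\ell_M(\alpha). \]
\end{theorem}

Brock, Masur and Minsky attached ending laminations to WP geodesics and proposed that the same curves are short in the two settings.

\begin{conjecture}[{Short Curve Conjecture \cite[Conjecture 1.8]{BMM1}}]\label{scc}
Let $g$ be a bi-infinite WP geodesic with filling ending laminations, and let $M$ be the doubly degenerate manifold with the same ending laminations. Then, with quantifiers depending only on $\Sigma$:
\begin{enumerate}
\item[(a)] if $\ell_M(\alpha)$ is small, then $\inf_t\ell_\alpha(g_t)$ is small;
\item[(b)] if $\inf_t\ell_\alpha(g_t)$ is small, then $\ell_M(\alpha)$ is small.
\end{enumerate}
\end{conjecture}

They proved that a WP geodesic stays in the thick part exactly when all of its subsurface coefficients are bounded, and that it then fellow travels a Teichm\"uller geodesic \cite{BMM2}. Modami \cite{Mod} controlled short curves for the class of narrow end invariants. Later, Minsky and Modami \cite{MiMo} showed that direction (b) fails: a curve can become short indirectly, without bounding any subsurface of large coefficient.

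Our main theorem places no restriction on the geodesic. Throughout, $\Sigma$ is an orientable surface of finite type with nontrivial Teichm\"uller space. We write $d_\Pa(X,X')$ for the distance in $\Pa(\Sigma)$ between Bers pants decompositions of $X$ and $X'$.

\begin{mtheorem}
There is a constant $C=C(\Sigma)$ with the following property. Let $X,X'\in\T(\Sigma)$, let $\alpha$ be a curve, and let $\ell_{\min}$ be the minimum of $\ell_\alpha$ along the WP geodesic from $X$ to $X'$. Then
\begin{equation}\label{upper}
\min\{1,\ell_{\min}\}\le\frac{C}{\omega_\alpha(X,X')},
\end{equation}
and
\begin{equation}\label{lower}
\frac1{\ell_{\min}}\le C\Big(1+d_\alpha(X,X')+d_\Pa(X,X')^2+\frac1{\ell_\alpha(X)}+\frac1{\ell_\alpha(X')}\Big).
\end{equation}
\end{mtheorem}

The two bounds agree when the endpoints are thick and $d_\alpha$ is large and at least $d_\Pa^2$, so the rate in \eqref{upper} is optimal. They do not agree in general. Indeed, by \cite{MiMo} the right side of \eqref{lower} cannot be replaced by any function of $\omega_\alpha$ and the lengths at the endpoints. Combining \eqref{upper} with Theorem \ref{bcm} settles the remaining half of the conjecture.

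\begin{corollary}\label{short}
Conjecture \ref{scc}(a) holds. More precisely, if $\ell_M(\alpha)$ is below a constant depending only on $\Sigma$, then
\[ \inf_t\ell_\alpha(g_t)\le C\,|z_M(\alpha)|\le C'\sqrt{\ell_M(\alpha)} . \]
\end{corollary}

The WP metric is coarsely blind to twisting and to the depth of excursions into the thin part, and the Teichm\"uller metric $d_\T$ measures both. Our estimates show that WP geodesics are nevertheless efficient for $d_\T$.

\begin{theorem}\label{teich}
There is $C=C(\Sigma)$ such that the following hold for the WP geodesic joining any two points $X,X'\in\T(\Sigma)$.
\begin{enumerate}
\item[(a)] Its Teichm\"uller length is at most $C\,d_\T(X,X')+C$. Thus every WP geodesic, parametrized by Teichm\"uller arclength, is a uniform Teichm\"uller quasi-geodesic.
\item[(b)] For every point $Z$ on it and every curve $\gamma$, extremal length satisfies
\[ \Ext_Z(\gamma)\le C\max\{\Ext_X(\gamma),\Ext_{X'}(\gamma)\}. \]
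\end{enumerate}
\end{theorem}

By Kerckhoff's formula for $d_\T$ in terms of extremal length \cite{Ker}, part (b) gives a statement with purely additive error.

\begin{corollary}
A WP geodesic with endpoints in a Teichm\"uller ball of radius $\varrho$ stays in the concentric ball of radius $\varrho+C(\Sigma)$.
\end{corollary}

Analogues of (a) are known for lines of minima \cite{CRS} and grafting rays \cite{CDR}. The analogue of (b) for Teichm\"uller geodesics is due to Lenzhen and Rafi \cite{LR}.

The proofs start from the formula of Wolf \cite{Wolf} for the Hessian of length, and from Wolpert's observation that this Hessian is comparable to the integral of a positive, slowly varying function \cite{Wol08}. We add three things. First, length remains convex after the thin part is discounted by a small power of the injectivity radius (Lemma \ref{convex}). Second, we give versions of Wolpert's collar expansions \cite{Wol08,Wol09} whose errors involve only the motion of the surface next to the collar (Section \ref{collars}). The associated Clairaut relation was used by Burns, Masur and Wilkinson \cite{BMW}. Third, we prove a maximum principle for distances between geodesics in the universal cover (Theorem \ref{maintech}). That step uses compactness, so our constants are not effective.

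\section{Preliminaries}\label{pre}

Until Section \ref{punct}, $\Sigma$ is closed. Its fundamental group is $\Gamma$ and its universal cover is $\HH$. The letters $c$ and $C$ denote positive constants that may change from line to line and depend only on $\Sigma$, unless we say otherwise. The same applies to $O(\cdot)$ and $\asymp$. A \emph{curve} is an isotopy class of essential simple closed curves, usually realized by its geodesic. We use the collar lemma and Bers' theorem freely \cite{Bus}. The constant $\eps_0>0$ is small and is fixed in Section \ref{collars}.

Any two points of $\T(\Sigma)$ are joined by a unique WP geodesic, and length functions are convex along it \cite{Wol87}. We also use the inequality $d_{WP}\le Cd_\T$ \cite{Lin}, and Wolpert's inequality $|\log(\ell_\gamma(X)/\ell_\gamma(X'))|\le 2d_\T(X,X')$.

A \emph{line} is a pair of distinct points of $\pd\Gamma$, realized as a geodesic in $\HH$ for each hyperbolic metric. Whether two lines cross, and whether one separates two others, does not depend on the metric. Two lines are \emph{disjoint} if their closures are disjoint.

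Let $\wt\delta$ be a lift of a curve $\delta$, and write $\delta$ also for a generator of its stabilizer. In Fermi coordinates about $\wt\delta$,
\[ g=ds^2+R^2d\theta^2,\qquad R=\ell_\delta\cosh s,\qquad \theta\circ\delta=\theta+1 . \]
The function $\theta$ extends to the two open arcs of $\pd\Gamma$ bounded by $\wt\delta$. For a line $A$ with an endpoint $\xi_\pm$ on the side $\pm s>0$, define $\tw(A)=\theta(\xi_+)-\theta(\xi_-)$. The order on each arc and the action of $\delta$ are topological, so
\begin{equation}\label{floor}
\text{$\lfloor\theta(\xi)-\theta(\xi')\rfloor$ is independent of the metric if $\xi,\xi'$ lie in the same arc.}
\end{equation}
Hence $|\tw_X(A)-\tw_{X'}(A)|$ depends on $A$ only up to an error of $2$. We let $d_\delta(X,X')$ be its supremum over $A$. Up to a bounded error, this is the annular distance between short markings of $X$ and $X'$ \cite{Min96,Raf07}. For a non-annular subsurface $Y$, we let $d_Y(X,X')$ be the diameter of the projections of Bers decompositions of $X$ and $X'$ to the arc and curve graph of $Y$.

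\begin{lemma}\label{common}
Suppose a curve $\beta$ crosses $\alpha$ and has length at most $L$ on both $X$ and $X'$. Then $d_\alpha(X,X')\le C(L)$, and $d_Y(X,X')\le C(L)$ for all $Y\in\Y(\alpha)$.
\end{lemma}

\begin{proof}
By the collar lemma, $\beta$ meets both Bers decompositions a bounded number of times. This bounds $d_Y$. Also $\ell_\alpha\ge c(L)$ on both surfaces. If a lift $\wt\beta$ crosses $\wt\alpha$, then at least $|\tw(\wt\beta)|-C(L)$ of its translates under $\langle\alpha\rangle$ meet one unit ball. Distinct lifts of $\beta$ are uniformly separated, so $|\tw(\wt\beta)|\le C(L)$ on both surfaces.
\end{proof}

We need three published estimates, which we state in the forms that we use.

\begin{theorem}[Masur--Schleimer \cite{MS}]\label{ms}
Let $S$ be a compact surface with a boundary component $\alpha$, and let $\mathcal A$ be the graph of essential arcs with both endpoints on $\alpha$. For every large $K$ and all $x,x'\in\mathcal A$,
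\[ 1+d_{\mathcal A}(x,x')\asymp 1+\sum_Y[d_Y(x,x')]_K, \]
where $Y$ ranges over the non-annular essential subsurfaces with $\alpha\subset\pd Y$, and the constants depend on $S$ and $K$.
\end{theorem}

\begin{theorem}[{Rafi \cite[Theorem 6.1]{Raf07}}]\label{rafi}
For every curve $\delta$,
\[ \log\big(1+\min\{1,\ell_\delta(X)\}\,d_\delta(X,X')\big)\le C(1+d_\T(X,X')). \]
Moreover $\sum_\delta\log\big(1+[d_\delta(X,X')]_K\big)\le C(1+d_\T(X,X'))$, where the sum is over the curves of length at least $\eps_0$ on both surfaces.
\end{theorem}

\begin{theorem}[{Minsky \cite[Theorem 4.2]{Min96}}]\label{ext}
If $\ell_\gamma>\eps_0$, then
\[ \Ext(\gamma)^{1/2}\asymp\ell_\gamma+\sum_{\ell_\delta\le\eps_0}i(\gamma,\delta)\big(\ell_\delta^{-1/2}+|\tw(\wt\gamma)|\,\ell_\delta^{1/2}\big), \]
where $\wt\gamma$ is a lift of $\gamma$ crossing $\wt\delta$.
\end{theorem}

In the remaining case $\ell_\gamma\le\eps_0$ we have $\Ext(\gamma)\asymp\ell_\gamma$. For every curve, $\Ext(\gamma)\ge c\max\{\ell_\gamma,\ell_\gamma^2\}$.

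\section{Length functions}\label{length}

Up to a constant factor, the WP metric is the quotient of the $L^2$ metric on the space of hyperbolic metrics \cite{Tro}. A WP geodesic therefore lifts to a smooth path $g_t$ of hyperbolic metrics on the fixed surface $\Sigma$ whose velocity $k=\dot g$ is trace-free and divergence-free. Equivalently, $k$ is the real part of a holomorphic quadratic differential. We always use this lift. Dots denote derivatives in $t$, and $\|k\|$ is the $L^2$ norm.

Put $\mu^2=|k|^2/8$, so that $\mu$ is the modulus of the harmonic Beltrami differential. Let $u>0$ be the solution of
\[ \Delta u-2u=-2\mu^2 . \]
The first assertion of the next lemma is a form of the known geodesic equation \cite{Wolf,Yam}.

\begin{lemma}\label{local}
We have $\ddot g=2(\mu^2+u)g-2\nabla^2u$. For each $j\ge0$, pointwise,
\[ |\nabla^jk|^2+|\nabla^j\ddot g|+|\nabla^ju|\le C_j\,u . \]
\end{lemma}

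\begin{proof}
Since $k$ is trace-free, the acceleration of $g_t$ in the $L^2$ metric on all Riemannian metrics is $\ddot g-\frac34|k|^2g$. The path minimizes energy among paths of hyperbolic metrics, so this acceleration is orthogonal to the kernel of the linearized curvature. It therefore lies in the image of the adjoint:
\[ \ddot g-6\mu^2g=\nabla^2f+(f-\Delta f)g \]
for some function $f$. Differentiating $\operatorname{tr}_gk=0$ gives $\operatorname{tr}_g\ddot g=8\mu^2$. Hence $\Delta f-2f=4\mu^2$, so $f=-2u$, and the equation follows.

The Green's function of $2-\Delta$ on $\HH$ is positive, so $u(x)\ge c\int_{B(x,1)}\mu^2$. The Cauchy estimates then give $|\nabla^jk|^2\le C_ju$. In particular $|\Delta u|\le Cu$, so $u$ satisfies Harnack's inequality on unit balls. Interior elliptic estimates give the remaining bounds.
\end{proof}

Thus $u$ changes by a bounded factor over a bounded distance. Since $\int_\Sigma u=\int_\Sigma\mu^2$, it follows that
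\begin{equation}\label{thick}
u\le C(\eps)\|k\|^2\quad\text{wherever the injectivity radius is at least $\eps$.}
\end{equation}

Next we define a weight that discounts the thin part. Fix a smooth function $\varphi\colon\mathbb R\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[4,\infty)$. For a small $\eta>0$ put
\[ \rho(x)=\sum_{h\in\Gamma}\varphi\big(d(x,hx)^2\big),\qquad w=\rho^{-\eta},\qquad \hat g=w^2g . \]
Then $w\le1$, and $w\ge c(\eps)$ where the injectivity radius is at least $\eps$. In the Fermi coordinates of any curve, $w\le R^\eta$ where $R\le1$.

Covering $B(x,2)$ by balls of radius $1/2$ shows that the sum has at most $C\rho(x)$ nonzero terms. We differentiate each term using the first and second variation formulas for the energy of a segment, and apply Lemma \ref{local}. For $\lambda=\log w$ this gives
\begin{equation}\label{weight}
|\nabla\lambda|+|\nabla^2\lambda|\le C\eta,\qquad |\dot\lambda|+|\nabla\dot\lambda|\le C\eta\sqrt u,\qquad |\ddot\lambda|\le C\eta u .
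\end{equation}
For small $\eta$, the metric $\hat g$ is therefore negatively curved. Each nontrivial $\gamma\in\Gamma$ has a unique closed $\hat g$-geodesic $\hat\gamma$, which varies smoothly with $t$. We write $\hat\ell_\gamma$ for its length and $\hat d$ for the distance on $\HH$.

The $\hat g$-geodesics have $g$-curvature $O(\eta)$, which we may assume is at most $1/2$. At a local maximum $d$ of the distance to a line, a path has curvature at least $\tanh d$. So a $\hat g$-geodesic segment stays within distance $1$ of the line through its endpoints, and a lift of $\hat\gamma$ stays within distance $1$ of the axis of $\gamma$. In particular,
\begin{equation}\label{compare}
\hat d(x,y)\asymp\int_{[x,y]}w\,ds .
\end{equation}

Along a path with unit tangent $T$ and unit normal $N$, put $P=\frac12k(T,T)$ and $Q=\frac12k(T,N)$. Then $\mu^2=P^2+Q^2$. Primes denote derivatives in $g$-arclength.

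\begin{lemma}\label{convex}
If $\eta$ is small enough, then for every nontrivial $\gamma\in\Gamma$,
\begin{equation}\label{hatconvex}
\frac{d^2}{dt^2}\hat\ell_\gamma\ge\frac12\int_{\hat\gamma}wu\,ds .
\end{equation}
The hyperbolic length satisfies $\dot\ell_\gamma=\int_\gamma P\,ds$ and
\begin{equation}\label{wolf}
\ddot\ell_\gamma=\min_U\int_\gamma\big(u+U^2+(U'+Q)^2\big)\,ds\asymp\int_\gamma u\,ds ,
\end{equation}
where $U$ ranges over the smooth functions on $\gamma$.
\end{lemma}

Formula \eqref{wolf} is equivalent to Wolf's \cite{Wolf}.

\begin{proof}
We work at $t=0$. The curve $\hat\gamma$ is critical for $\hat g_0$-length. Hence the second derivative of $\hat\ell_\gamma$ is the minimum over $U$ of the second derivative of the $\hat g_t$-length of the curve $\exp(tUN)$, where $\exp$ refers to $g_0$. The minimum is attained when $U$ is the normal velocity of the closed $\hat g_t$-geodesics.

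Let $V_t$ be the $g_t$-speed of $\exp(tUN)$, and let $\mathcal E$ denote any term of size $O(\eta)(u+U^2)$. Recall that $\hat\gamma$ has curvature $O(\eta)$. Expanding in Fermi coordinates about $\hat\gamma$ and using Lemma \ref{local}, we find
\begin{align*}
V_t^2=1&+t\big(2P+O(\eta)U\big)\\
&+t^2\big(U^2+U'^2+U(\nabla_Nk)(T,T)+4QU'+\mu^2+u-u''+\mathcal E\big)+O(t^3).
\end{align*}
The tensor $k$ is Codazzi, so $(\nabla_Nk)(T,T)=(\nabla_Tk)(N,T)=2Q'+O(\eta)\sqrt u$. Taking the square root subtracts $P^2$ from the second-order term, and gives
\[ \ddot V_0=u+U^2+(U'+Q)^2+(2UQ-u')'+\mathcal E . \]
By \eqref{weight}, the first derivative of $\lambda$ along the variation is $O(\eta)(\sqrt u+|U|)$, and the second is of type $\mathcal E$. So the second derivative of $wV_t$ is $w(\ddot V_0+\mathcal E)$. Since $|w'|\le C\eta w$, integration by parts turns $\int w(2UQ-u')'$ into $\int w\mathcal E$. The second derivative of length is therefore
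\[ \int_{\hat\gamma}w\big(u+U^2+(U'+Q)^2+\mathcal E\big)\,ds . \]
For small $\eta$ this gives \eqref{hatconvex}. Taking $\eta=0$ gives \eqref{wolf}, where the upper bound comes from $U=0$.
\end{proof}

We fix $\eta$ from now on. The next lemma turns a bound on a convex function into a bound on distance traveled, however unevenly the motion is distributed in time.

\begin{lemma}\label{speed}
Let $F$ be a $C^2$ function on an interval, with $\max F-\min F\le G$. Let $v\ge0$ be Lipschitz, with $v^2\le\ddot F$ and $|\dot v|\le\ddot F$ almost everywhere. Then $\int v\,dt\le6G+4\sqrt G$.
\end{lemma}

\begin{proof}
Split the interval at a minimum of $F$. It suffices to bound the integral by $3G+2\sqrt G$ when $F$ is nondecreasing on $[0,T]$. In that case $\dot F(T/2)\le2G/T$, so $\ddot F(t_*)\le4G/T^2$ for some $t_*\le T/2$. Hence
\[ v(t)\le v(t_*)+|\dot F(t)-\dot F(t_*)|\le 2\sqrt G/T+\dot F(t)+2G/T . \]
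Now integrate.
\end{proof}

Let $\beta$ be a primitive closed geodesic, not necessarily simple, with length in $[1/L,L]$. It cannot go deep into a collar, so the injectivity radius along it is at least $c(L)$. Consequently $w\ge c(L)$ near $\beta$, and at most $C(L)$ lifts of $\beta$ meet any unit ball.

\begin{lemma}\label{gain}
Suppose that on some time interval $\ell_\beta$ stays in $[1/L,L]$ and varies by at least $1/L$. Suppose that $F$ is nondecreasing there and $\ddot F\ge n\max_\beta u$. Then $F$ increases by at least $c(L)\,n$.
\end{lemma}

\begin{proof}
By Lemma \ref{convex}, both $\dot\ell_\beta^2$ and $|\ddot\ell_\beta|$ are at most $C(L)\max_\beta u$. Apply Lemma \ref{speed} to $v=|\dot\ell_\beta|$ and the function $C(L)F/n$.
\end{proof}

\section{Collars}\label{collars}

In this section $\delta$ is a curve with $\ell=\ell_\delta\le\eps_0$ at all times under consideration. We work in the annular cover $\HH/\langle\delta\rangle$. Let $D(x)=d(x,\delta x)$. Since $\sinh(D/2)=\sinh(\ell/2)\cosh s$, the functions $D$ and $R$ are comparable wherever either is bounded.

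The annulus $\{R\le1\}$ embeds in $\Sigma$. On each side of it, the complement contains an embedded essential arc of length at most $L_0=L_0(\Sigma)$ with both endpoints on the boundary circle of that side. To find one, expand the circle. For reasons of area it soon touches itself or the other circle, and in the second case we go around the other circle.

Choose $\Lambda\ge6$ so that the $(4L_0+8)$-neighborhood of $\{1/4\le D\le4\}$ lies in $\{1/\Lambda\le D\le\Lambda\}$. Then take $\eps_0$ sufficiently small in terms of $\Lambda$ and $\Sigma$. Let $\chi$ be a smooth cutoff equal to $1$ on $[1/\Lambda,\Lambda]$ and supported in $[1/2\Lambda,2\Lambda]$. We measure the motion of the surface next to the collar by
\[ m=\max\,\chi(D)|k|,\qquad u_*=\max\{u(x):1/2\Lambda\le D(x)\le2\Lambda\}. \]
At a fixed point of the support of $\chi(D)$, Lemma \ref{local} gives $|\dot D|\le C\sqrt u$ and $|\pd_t|k||\le Cu$. So $m$ is Lipschitz in $t$. Using also \eqref{thick},
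\begin{equation}\label{m}
m^2\le Cu_*,\qquad |\dot m|\le Cu_*,\qquad u_*\le C\|k\|^2 .
\end{equation}

In the flat coordinate $\zeta=\theta+i\int ds/R$ we have $k=\operatorname{Re}(\phi\,d\zeta^2)$, with $\phi$ holomorphic and $|k|\asymp|\phi|/R^2$. Write $k=k_0+k_1$, where $k_0$ comes from the constant Fourier coefficient of $\phi$. In the orthonormal frame associated with $(s,\theta)$,
\[ (k_0)_{\theta\theta}=-(k_0)_{ss}=\frac{2a}{\cosh^2s},\qquad (k_0)_{s\theta}=\frac{2b}{\cosh^2s} \]
for some numbers $a(t)$ and $b(t)$. Note that $\dot\ell=\ell a$.

On the circles $D=6$ we have $|\phi|\le Cm$. The nonconstant modes decay exponentially with the flat distance from these circles, which is at least $c/R$ where $D\le5$. Hence
\begin{equation}\label{modes}
\ell^2(|a|+|b|)\le Cm,\qquad\text{and}\qquad |k_1|\le CmR^2\ \text{ where }D\le5 .
\end{equation}

\begin{lemma}\label{ode}
We have $\ddot\ell\ge c\ell(a^2+b^2)+c\ell^2u_*$, and
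\[ \ddot\ell=\ell\big(\tfrac12a^2+\tfrac32b^2\big)+O(\ell^2u_*),\qquad \frac{d}{dt}(\ell b)=-\ell ab+O(\ell^2u_*). \]
\end{lemma}

\begin{proof}
Bars denote averages over the circles on which $s$ is constant. Put $\LL f=f''+f'\tanh s-2f$. Then $\LL\bar u=-2\overline{\mu^2}\le0$ and $\LL\sinh s=0$. So the Wronskian $\cosh s\,(\bar u'\sinh s-\bar u\cosh s)$ is nonincreasing for $s\ge0$, and it is negative at $s=0$. Thus $\bar u/\sinh s$ decreases for $s>0$. The other side is the same. The circles with $D\le2\Lambda$ have bounded length, so Harnack's inequality gives $u_*\le C\bar u(0)/\ell$. Also $a^2+b^2\le C\bar u(0)$. The first assertion now follows from \eqref{wolf}.

Since $\LL(\cosh^{-2}s)=-4\cosh^{-4}s$, the function
\[ e=\bar u-\frac{a^2+b^2}{2\cosh^2s} \]
satisfies $\LL e=-\overline{|k_1|^2}/4\le0$. The maximum principle on the whole line gives $e\ge0$. On $\{R\le1\}$ we have $\LL e\ge-Cu_*R^2$ and $\LL(4R-R^2)\le-4R^2$, and $e\le u_*$ on the boundary. So $e\le Cu_*R$ there. Hence
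\[ \int_\delta u\,ds=\tfrac12\ell(a^2+b^2)+O(\ell^2u_*). \]
The rest of the minimum in \eqref{wolf} lies between $\ell b^2$ and $\int_\delta Q^2=\ell b^2+O(\ell^5m^2)$. This proves the formula for $\ddot\ell$.

That formula holds for every tangent vector $k$, so it describes $\operatorname{Hess}\ell$. The complex structure $\mathbf J$ of $\T(\Sigma)$ is parallel, and it rotates $(a,b)$ through a right angle. The function $u$ associated with $k\pm\mathbf Jk$ is twice the one associated with $k$. We may therefore compute $\frac d{dt}\,d\ell(\mathbf Jk)=\operatorname{Hess}\ell(k,\mathbf Jk)$ by polarization, with the same error. The result is the last formula.
\end{proof}

\begin{lemma}\label{steps}
Let $X$ and $X'$ be the initial and final points of a time interval $I$, and let $A$ be a line crossing $\wt\delta$. Then
\begin{gather}
\tw_{X'}(A)-\tw_X(A)=\pi\int_I\frac b\ell\,dt+O\Big(1+\int_Im\,dt\Big),\label{twist}\\
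\sum_{Y\in\Y(\delta)}[d_Y(X,X')]_K\le C\Big(1+\int_Im\,dt\Big).\label{arcs}
\end{gather}
\end{lemma}

\begin{proof}
The Fermi coordinates of a fixed point of $\HH$ depend on $t$. Let $S=\dot s$ and $\Theta=\dot\theta$, which are functions on the annular cover. Differentiating $g=ds^2+R^2d\theta^2$ gives, in the orthonormal frame,
\[ k_{ss}=2\pd_sS,\qquad k_{s\theta}=\frac{\pd_\theta S}R+R\,\pd_s\Theta,\qquad k_{\theta\theta}=2\big(a+S\tanh s+\pd_\theta\Theta\big). \]
Averaging the second equation gives $\pd_s\bar\Theta=2b/(\ell\cosh^3s)$.

The functions $S_1=S-\bar S$ and $\Theta_1=\Theta-\bar\Theta$ satisfy the same three equations, with $k_1$ in place of $k$ and with $a$ deleted. Eliminating $\Theta_1$ from the last two gives $\ell^{-2}\pd_\theta^2S_1-S_1=O(|\nabla k_1|)$ on $\delta$. By \eqref{modes}, the Cauchy estimates and the maximum principle, $|S_1|\le Cm$ on $\delta$. The first equation and \eqref{modes} extend this bound to $\{D\le4\}$. The third equation then gives $|\Theta_1|\le Cm$ there. Since $\int_{\mathbb R}2\cosh^{-3}s\,ds=\pi$, we conclude that
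\begin{equation}\label{Theta}
\Theta(x_+)-\Theta(x_-)=\pi b/\ell+O(m)
\end{equation}
whenever $x_\pm$ lie on opposite sides of $\wt\delta$ and $1/4\le D(x_\pm)\le4$.

Cut $I$ into at most $1+2\int_Im$ steps, on each of which $\int m\le1/2$. At the start of a step, choose on each side an essential arc $\sigma_\pm$ of length at most $L_0$, as above. Lift it to start at a point $x_\pm$ with $R=1$. Its other endpoint provides $h_\pm\in\Gamma\setminus\langle\delta\rangle$ with $d(x_\pm,h_\pm x_\pm)\le L_0+1$.

Consider the initial ball of radius $2L_0+4$ about $x_\pm$. As long as it stays in $\{1/\Lambda\le D\le\Lambda\}$, lengths in it change by a factor of at most $e^{1/4}$. This in turn keeps $D(x_\pm)$ in $(1/4,4)$ and keeps the ball in that region. By continuity these bounds hold throughout the step. In particular $d(x_\pm,h_\pm x_\pm)\le C$ throughout.

Let $\mathcal C$ be the lift of the standard collar that contains $\wt\delta$. The convex set $h_\pm\mathcal C$ is disjoint from $\mathcal C$. It passes within bounded distance of $x_\pm$, and so it lies on the same side of $\wt\delta$. The function $\theta$ varies by $O(1)$ along any geodesic that avoids $\mathcal C$, and $|\nabla\theta|=1/R$ is bounded near $x_\pm$. So at each time in the step, the value of $\theta$ at an endpoint of $h_\pm\wt\delta$ is $\theta(x_\pm)+O(1)$. By \eqref{floor}, the change in $\tw(A)$ over the step equals the change in $\theta(x_+)-\theta(x_-)$, up to $O(1)$. Integrating \eqref{Theta} and summing over the steps proves \eqref{twist}.

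At the end of a step, $\sigma_\pm$ still has bounded length. Its endpoints are at bounded distance from the circle $R=1$, and it lies where the injectivity radius is bounded below. As an arc in $\Sigma\setminus\delta$, it therefore has bounded intersection number with the arc chosen for the next step. So on each side the arcs travel a distance $O(1+\int_Im)$ in the arc graph of Theorem \ref{ms}. At the two ends of $I$ they meet the Bers decompositions boundedly many times. That theorem now gives \eqref{arcs}.
\end{proof}

\begin{lemma}\label{mono}
Suppose $\ell$ is monotone on $I$, with minimum $\ell_1$ and maximum $\ell_2$. Then
\[ \int_Im\,dt\le\frac C{\ell_1},\qquad \int_I(|a|+|b|)\,dt\le C\Big(1+\log\frac{\ell_2}{\ell_1}\Big), \]
and $\tw(A)$ changes by at most $C/\ell_1$ on $I$ for every line $A$ crossing $\wt\delta$.
\end{lemma}

\begin{proof}
Consider a subinterval on which $\ell_0\le\ell\le2\ell_0$. By \eqref{m} and Lemma \ref{ode}, we may apply Lemma \ref{speed} to $v=m$ and $F=C\ell/\ell_0^2$. This gives $\int m\le C/\ell_0$.

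Lemma \ref{ode} also shows that the derivatives of $\ell a$ and $\ell b$ are $O(\ddot\ell)$. So Lemma \ref{speed} applies to $v=\ell(|a|+|b|)/\ell_0$ and $F=C\ell/\ell_0$, and gives $\int(|a|+|b|)\le C$. Now sum over $\ell_0=2^j\ell_1$ and use \eqref{twist}.
\end{proof}

The last lemma says that $\ell$ can turn around at a small value only through twisting or through motion next to the collar. Qualitative statements of this kind, for geodesics of bounded length, appear in \cite{Wol03,BMM2,Mod}.

\begin{lemma}\label{bounce}
There is $N=N(\Sigma)\ge2$ with the following property. Let $\eps$ be the minimum of $\ell$ on an interval $J$, and suppose $\ell\ge N^2\eps$ at both endpoints $X,X'$ of $J$. Let $F$ be a $C^2$ function on $J$ with $\ddot F\ge u_*$ and $\max F-\min F\le G$. Then for every line $A$ crossing $\wt\delta$,
\[ 1/\eps\le C\big(1+G+|\tw_{X'}(A)-\tw_X(A)|\big). \]
\end{lemma}

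\begin{proof}
We will choose $N$, then $N'$, then a small $\kappa>0$. We may assume $\eps G\le\kappa$, since otherwise the conclusion is immediate. Put the minimum at $t=0$, and reverse time if necessary so that $\dot F(0)\ge0$. Set $r=\sqrt\ell$, $r_0=\sqrt\eps$ and $p=\ell^2b$. Lemma \ref{ode} becomes
\begin{equation}\label{clairaut}
\ddot r=\tfrac34p^2r^{-7}+O(r^3u_*),\qquad \dot p=O(r^6u_*).
\end{equation}
Let $W(t)=|\int_0^tu_*|$ and $V(t)=|\int_0^tW|$. Since $r$ is monotone on each side of $0$,
\begin{equation}\label{pdrift}
|p(t)-p(0)|\le Cr(t)^6W(t).
\end{equation}
Let $\tau>0$ be the time at which $r=2r_0$. Then $\dot F(0)\le G/\tau$. So $V(t)\le G$ for $t\ge0$, and $V(t)\le(1+|t|/\tau)G$ for $t\le0$.

The function $W$ increases on $[0,\tau]$, so $(\tau-t)W(t)\le G$ there, and hence $\int_0^\tau(\tau-t)W^2dt\le G^2$. Integrating \eqref{clairaut} twice gives
\[ r_0\le C\big(p(0)^2\tau^2r_0^{-7}+r_0^5G^2+r_0^3G\big). \]
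For small $\kappa$ the last two terms can be absorbed on the left. Thus
\begin{equation}\label{p0}
|p(0)|\,\tau\ge c_0\eps^2,
\end{equation}
with $c_0$ independent of $N$.

Let $I=\{r\le Nr_0\}$. We claim that $I$ does not contain $-N'\tau$ if $N'\ge1$ is large in terms of $N$. Otherwise $W\le4G/\tau$ on $[-N'\tau/2,0]$. For small $\kappa$, \eqref{pdrift} and \eqref{p0} then give $|p|\ge|p(0)|/2$ on that interval. By \eqref{clairaut},
\[ r(-N'\tau/2)\ge\big(cN'^2N^{-7}-CN^3(1+N')\kappa\big)r_0 . \]
This exceeds $Nr_0$ for large $N'$ and small $\kappa$, which proves the claim.

Hence $V\le(1+N')G$ on $I$. By \eqref{pdrift},
\[ \int_I\frac b\ell\,dt=\int_I\frac p{r^6}\,dt=p(0)\int_Ir^{-6}\,dt+O\big((1+N')G\big). \]
By \eqref{p0}, the main term has modulus at least $c_0/(64\eps)$. By \eqref{m} and Lemma \ref{speed}, $\int_Im\le C(1+G)$. So \eqref{twist} shows that $\tw(A)$ changes on $I$ by at least $c_0/(64\eps)-C(1+N')(1+G)$. On the rest of $J$ it changes by at most $C/(N^2\eps)$, by Lemma \ref{mono}. We choose $N$ so that this last quantity is at most $c_0/(128\eps)$.
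\end{proof}

If $J$ has WP length $|J|$ and is parametrized at unit speed, then by \eqref{m} we may take $F$ to be a quadratic polynomial with $G=C|J|^2$. Under the hypothesis of the lemma on the endpoints, this gives
\begin{equation}\label{bounce2}
1/\eps\le C\big(1+|J|^2+d_\delta(X,X')\big).
\end{equation}

\section{Proof of the main theorem}\label{mainproof}

Section \ref{collars} describes what happens while a curve is short. We must also show that its subsurface coefficients cannot grow while it is long. This rests on the following maximum principle.

For disjoint lines $A$ and $A'$, let $d_t(A,A')$ be their distance in $g_t$. Let $y$ and $y'$ be the endpoints of their common perpendicular, and put
\[ \Phi_t(A,A')=\hat d_t(y,y')\le d_t(A,A'). \]

\begin{theorem}\label{maintech}
For every $L$ there is $M(L)$ with the following property. If two disjoint lines satisfy $d_t(A,A')\le L$ at both endpoints of a WP geodesic segment, then $\Phi_t(A,A')\le M(L)$ along the whole segment.
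\end{theorem}

\begin{proof}
Fix a segment, and call a pair of lines \emph{admissible} if it satisfies the hypothesis. If $(A,A')$ is admissible, then so is any pair of disjoint lines that both separate $A$ from $A'$. Let $M$ be the supremum of $\Phi_t(A,A')$ over all times and all admissible pairs. It is finite, because the metrics along the segment are uniformly bilipschitz.

Suppose there is a sequence of segments with $M\to\infty$. For each one, choose a time $t_*$ and an admissible pair with $\Phi_{t_*}(A,A')\ge M-1$. Let $B$ be the common perpendicular at time $t_*$. We suppress the index of the sequence. In this proof, constants may depend on the sequence but not on the index. After passing to a subsequence, the surfaces $g_{t_*}$ converge geometrically to a possibly disconnected hyperbolic surface of finite area. We call a curve \emph{pinching} if its length at time $t_*$ tends to $0$.

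We will replace $(A,A')$ by a pair of axes that is almost as good, and then increase $\Phi$ by a definite multiple of $M$. We use repeatedly that two lines are disjoint if they cross $B$ at angles of at least $\pi/4$, at points at least $2$ apart.

\smallskip
\emph{Step 1: $B$ spends little length spiraling around pinching curves.}
Let $\delta$ be a pinching curve, of length $\ell$ at time $t_*$. Fix a large constant $H$. A \emph{spiral} is the intersection of $B$ with the $1$-neighborhood of a lift $\wt\delta$, provided that it has length at least $H$. We claim that the spirals have total length $o(M)$.

Let the $i$th spiral have length $X_i$. Choose a line $E_i$ perpendicular to the corresponding lift $\wt\delta$, and an integer $n_i\ge X_i/2\ell$, so that $E_i$ and $\delta^{n_i}E_i$ cross the spiral at angles of at least $\pi/4$ and at distance at least $2$ from its ends. All these lines are disjoint and separate $A$ from $A'$.

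Since $\ell_\delta$ is convex, we can move from $t_*$ in a direction in which it does not decrease. Stop at the time $t$ when it reaches $\eps_0$ or when the segment ends, and let $\ell'$ be its value then. At time $t_*$ we have $\tw(E_i)=0$. By Lemma \ref{mono}, at time $t$ we have $|\tw(E_i)|\le C/\ell\le n_i/2$, provided $H$ is large. So the projections of $E_i$ and $\delta^{n_i}E_i$ to $\wt\delta$ are at least $n_i\ell'/2\ge H/4$ apart.

The common perpendicular of $A$ and $A'$ at time $t$ crosses all these lines in the same order as $B$ does. It therefore contains disjoint subsegments, of lengths at least $n_i\ell'/4$, that lie within distance $1$ of lifts of $\delta$. If the segment has ended, then $\sum X_i\le2\ell'\sum n_i\le8L$. Otherwise $\ell'=\eps_0$ and $w\ge c$ on these subsegments. Then \eqref{compare} gives $\sum n_i\le CM$, so $\sum X_i\le C\ell M=o(M)$. This proves the claim.

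\smallskip
\emph{Step 2: trimming $B$.}
Closed geodesics are dense in the unit tangent bundle of the limit surface. By compactness, there are therefore primitive closed geodesics $\beta_1,\dots,\beta_\nu$ on $g_{t_*}$, with $\nu$ fixed and with lengths in $[c,C]$, that have the following property. If a line passes through a point $x$ outside the collars $\{R<1\}$ of the pinching curves, then a lift of some $\beta_j$ crosses it within distance $1$ of $x$, at an angle of at least $\pi/4$. Call a crossing of $B$ with a lift of some $\beta_j$ \emph{good} if it has such an angle and is at distance at least $2$ from the ends of $B$.

Consider a geodesic segment inside a lifted collar $\{R<1\}$. Along it $(\sinh s)''=\sinh s$. So on the part where $|s|\ge1$ we have $|s'|\ge c$ outside a set of bounded length. Since $w\le R^\eta$, that part contributes $O(1)$ to $\int w\,ds$. The part where $|s|\le1$ has length less than $H$ or belongs to a spiral.

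Now let $B_0$ be a subsegment of $B$ with $n$ good crossings. Remove the $1$-neighborhoods of these crossings and the $3$-neighborhoods of the ends of $B_0$. At most $n+1$ pieces remain, and each lies in a single lifted collar. By Step 1,
\begin{equation}\label{count}
\int_{B_0}w\,ds\le C(n+1)+o(M).
\end{equation}

After passing to a subsequence, each $\beta_j$ has either $o(M)$ good crossings or at least $cM$ of them. In the second case we call it \emph{heavy}. Applying \eqref{count} to $B$ shows that some $\beta_j$ is heavy. Let $q$ and $q'$ be the first and last good crossings with lifts of heavy geodesics. Call these lifts $E$ and $E'$, and let $\beta$ and $\beta'$ be the geodesics that they cover.

Applying \eqref{count} to the two pieces of $B$ outside $[q,q']$ gives $\hat d(q,q')\ge M-o(M)$. The crossing angles are at least $\pi/4$, so the common perpendicular of $E$ and $E'$ has its endpoints within bounded distance of $q$ and $q'$. Thus $(E,E')$ is admissible and
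\begin{equation}\label{almost}
\Phi_{t_*}(E,E')\ge M-o(M).
\end{equation}
Moreover, at least $cM$ lifts of $\beta$ separate $E$ from $E'$, and the same holds for $\beta'$.

\smallskip
\emph{Step 3: closing up.}
Let $h$ and $h'$ generate the stabilizers of $E$ and $E'$, and put $\gamma=hh'$. Consider a time $t$ at which $\ell_\beta$ and $\ell_{\beta'}$ are within a factor $2$ of their values at $t_*$, and at which $d=d_t(E,E')$ exceeds a large constant. Let $y\in E$ and $y'\in E'$ be the endpoints of the common perpendicular. We have
\[ \sinh\big(d(y',hy')/2\big)=\cosh d\,\sinh(\ell_\beta/2), \]
so $d(y',hy')\ge2d-C$. Similarly $d(y,h'y)\ge2d-C$. The $\gamma$-invariant broken path through $y'$, $y$, $hy$, $hy'$ and $\gamma y'$ is therefore a uniform quasi-geodesic. A lift of $\hat\gamma$ stays within distance $1$ of the axis of $\gamma$, so it fellow travels this path. It follows that
\begin{equation}\label{barbell}
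\hat\ell_\gamma(t)=2\Phi_t(E,E')+O(1).
\end{equation}
The segment $[y,y']$ crosses at least $cM$ lifts of each of $\beta$ and $\beta'$, and only boundedly many in each unit of length. By \eqref{hatconvex} and Harnack's inequality,
\begin{equation}\label{heavy}
\frac{d^2}{dt^2}\hat\ell_\gamma\ge cM\max_{\beta\cup\beta'}u .
\end{equation}

Move from $t_*$ in a direction in which the convex function $\hat\ell_\gamma$ does not decrease. Stop when $\ell_\beta$ or $\ell_{\beta'}$ has changed by a factor $2$, or when the segment ends. By \eqref{almost}, \eqref{barbell} and continuity, we have $d\ge\Phi_t(E,E')\ge M-o(M)$ up to the stopping time. So \eqref{barbell} and \eqref{heavy} remain valid. The segment cannot have ended, since $(E,E')$ is admissible. By Lemma \ref{gain}, $\hat\ell_\gamma$ has increased by at least $cM$. At the stopping time, then,
\[ \Phi_t(E,E')\ge M+cM-o(M)>M . \]
This contradicts the definition of $M$.
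\end{proof}

\begin{lemma}\label{long}
Suppose $\ell_\alpha\ge\eps_0$ along the WP geodesic from $X$ to $X'$. Then $d_\alpha(X,X')\le C$, and $d_Y(X,X')\le C$ for all $Y\in\Y(\alpha)$.
\end{lemma}

\begin{proof}
Write $d_*$ for any one of these distances. Let $H$ be a large constant, to be chosen in Case 2. Since $\hat\ell_\alpha$ is convex, we can cut the geodesic into at most four pieces, each of which falls under one of the following cases.

\smallskip
\emph{Case 1: $\hat\ell_\alpha$ is monotone and at most $H$.}
We may assume that it is nondecreasing. At every time, $\alpha$ is crossed by a curve $\beta$ of length at most $L=L(\Sigma)$. Indeed, either a Bers curve crosses $\alpha$, or $\alpha$ is a Bers curve of length at least $\eps_0$ and we take a shortest dual curve.

Follow the geodesic until $\ell_\beta$ reaches $2L$ or the piece ends. By Lemma \ref{common}, $d_*$ is bounded over this stretch. While $L\le\ell_\beta\le2L$, the curve $\hat\alpha$ crosses $\beta$, so \eqref{hatconvex} bounds the second derivative of $\hat\ell_\alpha$ below by $c\max_\beta u$. Unless the piece has ended, Lemma \ref{gain} shows that $\hat\ell_\alpha$ has increased by at least $c$. Now choose a new $\beta$ and repeat. There are at most $H/c+1$ stretches.

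\smallskip
\emph{Case 2: $\hat\ell_\alpha\ge H$.}
Consider triples $(\wt\alpha_-,\wt\alpha,\wt\alpha_+)$ of lifts of $\alpha$, with $\wt\alpha_\pm$ on opposite sides of $\wt\alpha$. Call a triple \emph{tight} at a given time if some point of $\wt\alpha$ is within $1/2$ of both $\wt\alpha_-$ and $\wt\alpha_+$. We will use that orthogeodesics of length at most $1/2$ in a surface with geodesic boundary are simple and pairwise disjoint. This follows by applying the collar lemma to the double.

We first show that $d_*$ is bounded between any two times at which the same triple is tight. Let $Y\in\Y(\alpha)$, and take a lift of $Y$ adjacent to $\wt\alpha$, say on the side of $\wt\alpha_+$. A segment from $\wt\alpha$ to $\wt\alpha_+$ leaves this lift through a boundary line that is determined by the triple. So one essential arc of $Y$ has length at most $1/2$ at both times. It meets both Bers decompositions boundedly many times, which bounds $d_Y$.

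For $d_\alpha$, let $A$ join an endpoint of $\wt\alpha_-$ to an endpoint of $\wt\alpha_+$. The line $\wt\alpha_\pm$ does not cross its translates, so its projection to $\wt\alpha$ has length at most $\ell_\alpha$. Hence $|\tw(A)|\le2+1/\eps_0$ at both times.

Now fix a time $t$ and a side of $\alpha$. Consider the points of $\alpha$ that have no other lift within distance $1/2$ on that side. The perpendicular segments of length $1/4$ at these points are disjoint, so the points form a set of bounded length. The remaining points are covered by boundedly many intervals, one for each end of a short orthogonal arc in $\Sigma\setminus\alpha$. Each interval stays within $1/2$ of a fixed lift.

Apply this to both sides. Since $\int_\alpha w\,ds\ge H$, there is a triple and an interval of $\wt\alpha$, lying within $1/2$ of both $\wt\alpha_\pm$, on which $\int w\,ds\ge cH-C$. Let $A$ and $A'$ be the perpendiculars to $\wt\alpha$ at distance $1$ inside the ends of this interval. They cross all three lifts, and $\Phi_t(A,A')\ge cH-C$ by \eqref{compare}.

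Choose $L_1$ so that any line crossing two lines more than $L_1$ apart passes within $1/4$ of the midpoint of their common perpendicular. Then choose $H$ so that $cH-C>M(L_1)$. By Theorem \ref{maintech}, the distance between $A$ and $A'$ exceeds $L_1$ at one endpoint of the piece. The triple is tight at that endpoint.

So every time in the piece is at bounded $d_*$-distance from one of the two endpoints. Sufficiently close times are at bounded $d_*$-distance from each other. By connectedness, the same is true of the two endpoints.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By convexity, the set $J=\{\ell_\alpha\le\eps_0\}$ is an interval. If it is empty, both inequalities follow from Lemma \ref{long}. Otherwise that lemma shows that $d_\alpha$ and each $d_Y$, for $Y\in\Y(\alpha)$, change by a bounded amount outside $J$.

Split $J$ at the minimum of $\ell_\alpha$. By Lemma \ref{mono}, the twisting over $J$ and the integral $\int_Jm$ are both at most $C/\ell_{\min}$. By \eqref{arcs}, the same bound holds for the sum of the coefficients $[d_Y]_K$ between the endpoints of $J$. Raising the threshold absorbs the bounded changes outside $J$. Hence $\omega_\alpha(X,X')\le C/\ell_{\min}$, which is \eqref{upper}.

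At each endpoint of $J$, the length of $\alpha$ is $\eps_0$, $\ell_\alpha(X)$ or $\ell_\alpha(X')$. If it is less than $N^2\ell_{\min}$ at either endpoint, then \eqref{lower} is immediate. Otherwise we apply \eqref{bounce2}. The twisting over $J$ is at most $d_\alpha(X,X')+C$, and $|J|\le C(1+d_\Pa(X,X'))$ by Brock's theorem. This gives \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{short}]
The ending lamination of a ray is the union of its pinching curves and of the supports of projective limits of its Bers curves \cite{BMM1}. Here $\lambda^\pm$ are minimal and filling. So there are times $t_n^\pm$, tending to the two ends of $g$, with Bers curves that converge projectively to measured laminations supported on $\lambda^\pm$. Every Hausdorff limit of these curves contains $\lambda^\pm$.

For each $Y\in\Y(\alpha)$, and for the annulus about $\alpha$, the projection of $g_{t_n^\pm}$ is therefore uniformly close to that of $\lambda^\pm$ once $n$ is large. Apply \eqref{upper} to these segments, one finite partial sum at a time. After raising the threshold we obtain
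\[ \min\{1,\inf_t\ell_\alpha(g_t)\}\le C/\omega_\alpha(\lambda^-,\lambda^+). \]
Theorem \ref{bcm} completes the proof.
\end{proof}

\section{The Teichm\"uller metric}

For a curve $\delta$, let $J_\delta$ be the interval on which $\ell_\delta\le\eps_0$, and let $\eps_\delta$ be the minimum of $\ell_\delta$ along the geodesic. Write $a_\delta$ and $b_\delta$ for the functions of Section \ref{collars}.

\begin{proof}[Proof of Theorem \ref{teich}(a)]
Parametrize the geodesic so that $\|k\|=1$. Put $\Delta=1+d_\T(X,X')$, so that its WP length is at most $C\Delta$. Let $\mathcal S$ be the set of curves with $\eps_\delta\le\eps_0/2$.

The Teichm\"uller norm of the velocity is at most $\sup\mu$. Outside the collars of those $\delta\in\mathcal S$ with $t\in J_\delta$, it is bounded by \eqref{thick}. Inside such a collar, \eqref{m} and \eqref{modes} give $\mu\le C(1+|a_\delta|+|b_\delta|)$. By Lemma \ref{mono}, the Teichm\"uller length is therefore at most
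\begin{equation}\label{sum}
C\Delta+C\sum_{\delta\in\mathcal S}\Big(1+\log\frac{\max_{J_\delta}\ell_\delta}{\eps_\delta}\Big).
\end{equation}
Each time lies in boundedly many of the intervals $J_\delta$, so $\sum|J_\delta|\le C\Delta$.

First consider the curves $\delta\in\mathcal S$ for which $J_\delta$ contains neither endpoint of the geodesic. Integrating $|k_0|^2$ over the collar gives $\ell_\delta a_\delta^2\le C\|k\|^2$, so $\sqrt{\ell_\delta}$ is Lipschitz on $J_\delta$. Hence $|J_\delta|\ge c$, and there are at most $C\Delta$ such curves. For each of them, \eqref{bounce2} and Lemma \ref{long} give
\[ \log(1/\eps_\delta)\le C\big(1+|J_\delta|+\log(1+[d_\delta(X,X')]_K)\big). \]
(If $\eps_\delta>\eps_0/N^2$, this is trivial.) By Theorem \ref{rafi}, these curves contribute at most $C\Delta$ to \eqref{sum}.

Boundedly many curves of $\mathcal S$ remain. For one of them, the lengths at the two ends of $J_\delta$ are $l=\min\{\eps_0,\ell_\delta(X)\}$ and $l'=\min\{\eps_0,\ell_\delta(X')\}$. Wolpert's inequality gives $|\log(l/l')|\le2\Delta$. Either $N^2\eps_\delta>\min\{l,l'\}$, or \eqref{bounce2} and Lemma \ref{long} give
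\[ l/\eps_\delta\le C\big(1+\Delta^2+l\,d_\delta(X,X')\big). \]
In both cases, using Theorem \ref{rafi} in the second, the corresponding term of \eqref{sum} is at most $C\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teich}(b)]
Let $E$ be the larger of $\Ext_X(\gamma)^{1/2}$ and $\Ext_{X'}(\gamma)^{1/2}$. By convexity, $\ell_\gamma\le C\min\{E,E^2\}$ along the whole geodesic. This settles the case $\ell_\gamma(Z)\le\eps_0$. In the other case it bounds the first term in Theorem \ref{ext}.

It remains to treat a curve $\delta$ with $\ell=\ell_\delta(Z)\le\eps_0$ and $n=i(\gamma,\delta)>0$. Fix a lift $\wt\gamma$ crossing $\wt\delta$, and write $\tw=\tw(\wt\gamma)$. We must show that $n\ell^{-1/2}$ and $n|\tw_Z|\ell^{1/2}$ are at most $CE$.

Let $e$ be an endpoint of $J_\delta$, and let $\ell_e$ be the length of $\delta$ there. Then
\begin{equation}\label{ends}
n\big(\ell_e^{-1/2}+|\tw_e|\,\ell_e^{1/2}\big)\le CE .
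\end{equation}
If $e$ is an endpoint of the geodesic, this is Theorem \ref{ext}. Otherwise $\ell_e=\eps_0$, and each of the $n$ passages of $\gamma$ through the collar has length at least $c(1+|\tw_e|)$.

We claim that $n\eps_\delta^{-1/2}\le CE$. If $\ell_e<N^2\eps_\delta$ at some endpoint $e$, this follows from \eqref{ends}. Otherwise, note that $\gamma$ crosses each of the two annuli $\{1/2\le R\le1\}$ at least $n$ times. By \eqref{wolf} and Harnack's inequality, $\ddot\ell_\gamma\ge cnu_*$ on $J_\delta$. So Lemma \ref{bounce} applies with $F=C\ell_\gamma/n$ and $G=CE/n$. Together with \eqref{ends}, it gives
\[ n/\eps_\delta\le C\Big(n+E+n\sum_e|\tw_e|\Big)\le CE\,\eps_\delta^{-1/2}. \]
This proves the claim, and hence $n\ell^{-1/2}\le CE$.

Finally, choose the endpoint $e$ so that $\ell_\delta$ does not decrease from $Z$ to $e$. By Lemma \ref{mono}, $|\tw_Z|\le|\tw_e|+C/\ell$. Therefore
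\[ n|\tw_Z|\,\ell^{1/2}\le n|\tw_e|\,\ell_e^{1/2}+Cn\ell^{-1/2}\le CE. \qedhere \]
\end{proof}

\section{Surfaces with punctures}\label{punct}

Let $S$ be a surface with punctures. Form a closed surface $\Sigma$ by attaching a one-holed torus at each puncture, and let $\mathcal Q$ be the multicurve along which the tori are attached. The stratum of $\mathcal Q$ is the metric product of $\T(S)$ with the Teichm\"uller spaces of these tori. It is totally geodesic in the completion of $\T(\Sigma)$, which is a CAT(0) space \cite{Mas,Wol03}.

Given $X,X'\in\T(S)$, define $X_n,X_n'\in\T(\Sigma)$ as follows. On $S$ they have the Fenchel--Nielsen coordinates of $X$ and $X'$. Their remaining coordinates agree, and these are fixed except that the curves of $\mathcal Q$ have length $1/n$. By the CAT(0) inequality, the geodesics from $X_n$ to $X_n'$ converge uniformly to a copy of the geodesic from $X$ to $X'$.

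Under this convergence, the hyperbolic lengths and twisting numbers of curves in $S$ converge. Projections to subsurfaces of $S$ agree in the limit up to a bounded error. By Theorem \ref{ext}, which holds for punctured surfaces as well, extremal lengths agree in the limit up to a bounded factor. For large $n$ we have $d_\Pa(X_n,X_n')\le C(1+d_\Pa(X,X'))$ by Brock's theorem, and $d_\T(X_n,X_n')\le d_\T(X,X')+C$ by Minsky's product regions theorem \cite{Min96}. Quasiconformal maps subconverge without increase of dilatation, so Teichm\"uller distance, and hence Teichm\"uller length, is lower semicontinuous in the limit.

The Main Theorem and Theorem \ref{teich} for $S$ now follow from the closed case. The corollaries follow from them exactly as before.

\begin{thebibliography}{BMM11}

\bibitem[APS08]{APS} J. Aramayona, H. Parlier, and K. J. Shackleton, \emph{Totally geodesic subgraphs of the pants complex}, Math. Res. Lett. \textbf{15} (2008), 309--320.

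\bibitem[Bro03]{Bro} J. Brock, \emph{The Weil--Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. \textbf{16} (2003), 495--535.

\bibitem[BCM12]{BCM} J. Brock, R. Canary, and Y. Minsky, \emph{The classification of Kleinian surface groups, II: The Ending Lamination Conjecture}, Ann. of Math. \textbf{176} (2012), 1--149.

\bibitem[BMM10]{BMM1} J. Brock, H. Masur, and Y. Minsky, \emph{Asymptotics of Weil--Petersson geodesics I: ending laminations, recurrence, and flows}, Geom. Funct. Anal. \textbf{19} (2010), 1229--1257.

\bibitem[BMM11]{BMM2} J. Brock, H. Masur, and Y. Minsky, \emph{Asymptotics of Weil--Petersson geodesics II: bounded geometry and unbounded entropy}, Geom. Funct. Anal. \textbf{21} (2011), 820--850.

\bibitem[BMW12]{BMW} K. Burns, H. Masur, and A. Wilkinson, \emph{The Weil--Petersson geodesic flow is ergodic}, Ann. of Math. \textbf{175} (2012), 835--908.

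\bibitem[Bus92]{Bus} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[CDR12]{CDR} Y.-E. Choi, D. Dumas, and K. Rafi, \emph{Grafting rays fellow travel Teichm\"uller geodesics}, Int. Math. Res. Not. (2012), 2445--2492.

\bibitem[CRS08]{CRS} Y.-E. Choi, K. Rafi, and C. Series, \emph{Lines of minima are uniformly quasigeodesic}, Pacific J. Math. \textbf{237} (2008), 21--44.

\bibitem[Ker80]{Ker} S. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology \textbf{19} (1980), 23--41.

\bibitem[LR11]{LR} A. Lenzhen and K. Rafi, \emph{Length of a curve is quasi-convex along a Teichm\"uller geodesic}, J. Differential Geom. \textbf{88} (2011), 267--295.

\bibitem[Lin74]{Lin} M. Linch, \emph{A comparison of metrics on Teichm\"uller space}, Proc. Amer. Math. Soc. \textbf{43} (1974), 349--352.

\bibitem[Mas76]{Mas} H. Masur, \emph{The extension of the Weil--Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. \textbf{43} (1976), 623--635.

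\bibitem[MM00]{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000), 902--974.

\bibitem[MS13]{MS} H. Masur and S. Schleimer, \emph{The geometry of the disk complex}, J. Amer. Math. Soc. \textbf{26} (2013), 1--62.

\bibitem[Min96]{Min96} Y. Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. \textbf{83} (1996), 249--286.

\bibitem[Min10]{Min10} Y. Minsky, \emph{The classification of Kleinian surface groups, I: Models and bounds}, Ann. of Math. \textbf{171} (2010), 1--107.

\bibitem[MiM21]{MiMo} Y. Minsky and B. Modami, \emph{Bottlenecks for Weil--Petersson geodesics}, Adv. Math. \textbf{381} (2021); arXiv:2001.11476.

\bibitem[Mod15]{Mod} B. Modami, \emph{Prescribing the behavior of Weil--Petersson geodesics in the moduli space of Riemann surfaces}, J. Topol. Anal. \textbf{7} (2015); arXiv:1212.0051.

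\bibitem[Raf05]{Raf05} K. Rafi, \emph{A characterization of short curves of a Teichm\"uller geodesic}, Geom. Topol. \textbf{9} (2005), 179--202.

\bibitem[Raf07]{Raf07} K. Rafi, \emph{A combinatorial model for the Teichm\"uller metric}, Geom. Funct. Anal. \textbf{17} (2007), 936--959.

\bibitem[TZ13]{TZ} S. J. Taylor and A. Zupan, \emph{Products of Farey graphs are totally geodesic in the pants graph}, arXiv:1307.7268.

\bibitem[Tro92]{Tro} A. Tromba, \emph{Teichm\"uller theory in Riemannian geometry}, Birkh\"auser, 1992.

\bibitem[Wolf12]{Wolf} M. Wolf, \emph{The Weil--Petersson Hessian of length on Teichm\"uller space}, J. Differential Geom. \textbf{91} (2012), 129--169.

\bibitem[Wol87]{Wol87} S. Wolpert, \emph{Geodesic length functions and the Nielsen problem}, J. Differential Geom. \textbf{25} (1987), 275--296.

\bibitem[Wol03]{Wol03} S. Wolpert, \emph{Geometry of the Weil--Petersson completion of Teichm\"uller space}, Surveys in Differential Geometry \textbf{VIII} (2003), 357--393.

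\bibitem[Wol08]{Wol08} S. Wolpert, \emph{Behavior of geodesic-length functions on Teichm\"uller space}, J. Differential Geom. \textbf{79} (2008), 277--334.

\bibitem[Wol09]{Wol09} S. Wolpert, \emph{Extension of the Weil--Petersson connection}, Duke Math. J. \textbf{146} (2009), 281--303.

\bibitem[Yam12]{Yam} S. Yamada, \emph{Local and global aspects of Weil--Petersson geometry}, arXiv:1206.2083.

\end{thebibliography}

\end{document}
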